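\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BZ{\mathbb Z}
\def\BR{\mathbb R}
\def\bT{\mathbb T}
\def\cR{\mathcal R}
\def\cS{\mathscr S}
\def\cM{\mathscr M}
\def\cF{\mathcal F}
\def\cY{\mathcal Y}
\def\hY{\widehat{\mathcal Y}}
\def\MF{\mathcal{MF}}
\def\La{\Lambda}
\def\la{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Quantum trace maps along geodesic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a quantum trace map for every maximal geodesic lamination of a closed surface. It embeds the Kauffman bracket skein algebra in a completed quantum torus, and at $q=1$ it expands trace functions as convergent series in the shear coordinates of Thurston and Bonahon. We obtain the coordinate changes which define the quantum Teichm\"uller space of a closed surface, and prove that its algebra of regular functions is exactly the skein algebra.
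\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum trace map for closed surfaces}
Fix a commutative domain $\cR$ and a unit $q\in\cR$. For a surface with an ideal triangulation, Bonahon and Wong \cite{BW} embedded the Kauffman bracket skein algebra in a quantum torus. At $q=1$ their \emph{quantum trace map} writes the trace of a curve in shear coordinates. L\^e \cite{Le} identified this map with Muller's embedding \cite{Mu}, in which a skein is multiplied by edges of the triangulation until it becomes a polynomial in the edges. He also realized the quantum Teichm\"uller space of Chekhov and Fock \cite{CF} inside the skew field of a skein algebra.

These results require punctures or marked points. In this paper $\Sigma$ is a \emph{closed} connected oriented surface of genus $g\ge2$, and $\cS$ is its skein algebra over $\cR$. Shear coordinates still exist \cite{Th,Bo}, with the triangulation replaced by a maximal geodesic lamination $\mu$. The integer transverse cocycles of $\mu$ form a lattice $\La=\La_\mu\cong\BZ^{6g-6}$, which carries Thurston's skew form $\omega$. A hyperbolic metric $X$ gives a length functional $\ell_X:\La\to\BR$, dual under $\omega$ to the shear cocycle of $X$. The map $X\mapsto\ell_X$ identifies the Teichm\"uller space with an open convex cone $C_\mu\subset\Hom(\La,\BR)$.

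Let $\cY(\mu)$ be the quantum torus with $\cR$-basis $\{y^h\mid h\in\La\}$ and product
$$y^hy^k=q^{\omega(h,k)}y^{h+k}.$$
Let $\hY(\mu)$ be the algebra of series $\sum c_hy^h$ such that, for every $X$ and $N$, only finitely many nonzero terms have $\ell_X(h)>-N$.

\begin{thm}\label{thm.1}
For every maximal geodesic lamination $\mu$ of $\Sigma$ there is a canonical injective $\cR$-algebra homomorphism
$$\tr_\mu:\cS\to\hY(\mu).$$
These maps are defined over $\BZ[q^{\pm1}]$ and are equivariant under the mapping class group. For a multicurve $\beta$, the maximum of $\ell_X$ on the support of $\tr_\mu(\beta)$ is the intersection number of $\beta$ with the horocyclic foliation $F_\mu(X)$.
\end{thm}

There is no further hypothesis on $\mu$. It may have finitely or uncountably many leaves, and it need not be measured or chain recurrent. The next theorem identifies the classical limit. We write $L_X(\gamma)$ for geodesic length.

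\begin{thm}\label{thm.2}
Suppose $\cR=\BZ$ and $q=1$. Let $\gamma$ be an essential simple closed curve and $\tr_\mu(\gamma)=\sum c_hy^h$. Then
$$2\cosh\big(L_X(\gamma)/2\big)=\sum_{h\in\La}c_h\,e^{\ell_X(h)/2},$$
and the series converges absolutely and locally uniformly on the whole Teichm\"uller space.
\end{thm}

In these coordinates the completion is needed for every $\mu$. Indeed, as $\ell_X\to0$ along a ray, $X$ leaves every compact set. So some curve has unbounded length, and its series is not a Laurent polynomial.

\subsection{The quantum Teichm\"uller space}
The foliations $\la=F_\mu(X)$ fill an open dense subset $\cF(\mu)$ of the space $\MF$ of nonzero measured foliations. Write $\ell_\la=\ell_X$, and let $\hY_\la(\mu)\supset\hY(\mu)$ be the algebra obtained by imposing the finiteness condition for $\ell_\la$ only. The degree $\deg_\la$ of a series is the maximum of $\ell_\la$ on its support. The degree $\deg_\la$ of a skein is the maximum of $i(\la,\beta)$ over the multicurves $\beta$ occurring in it. Almost every $\la$ is \emph{generic} in the sense of Section \ref{sec.generic}.

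\begin{thm}\label{thm.3}
Suppose $\cR$ is a field.

(a) For generic $\la\in\cF(\mu)$, the map $\tr_\mu$ extends to a degree preserving isomorphism from the $\deg_\la$-completion of the skew field of $\cS$ onto $\hY_\la(\mu)$. Hence for generic $\la\in\cF(\mu)\cap\cF(\mu')$ there are coordinate change isomorphisms
$$\Theta^\la_{\mu\mu'}=\tr_\mu\circ\tr_{\mu'}^{-1}:\hY_\la(\mu')\to\hY_\la(\mu),\qquad \Theta^\la_{\mu\mu'}\Theta^\la_{\mu'\mu''}=\Theta^\la_{\mu\mu''}.$$

(b) Call a family $(f_\mu)\in\prod_\mu\hY(\mu)$ \emph{regular} if $f_\mu=\Theta^\la_{\mu\mu'}(f_{\mu'})$ for all such $\mu,\mu',\la$. Then $x\mapsto(\tr_\mu(x))$ is an isomorphism from $\cS$ onto the algebra of regular families.
\end{thm}

\subsection{Method and earlier work}
For closed surfaces of genus at least two, Bloomquist, Karuo and L\^e \cite{BKL} embedded an associated graded algebra of $\cS$ in a quantum torus. Detcherry and Santharoubane \cite{DS} embedded $\cS$ in a localized quantum torus, by an analogue of Fenchel--Nielsen coordinates. Both constructions start from a pants decomposition. Classical abelianization on closed surfaces is studied in \cite{Fe,Bet}. Maps from skeins on a surface to skeins on a spectral cover are studied in \cite{NY,ELPS}.

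We follow the idea of Muller and L\^e. In place of monomials in the edges we use tangles $[a]$ with many strands running close to $\mu$. They $q$-commute up to errors of arbitrarily low degree, and $\tr_\mu(x)$ records the expansion of $x[a]$ for large $a$. Actions on large basis elements are also used in \cite{DS}, and expansions of theta functions appear as structure constants in \cite{GHKK}. The degree functions are those of March\'e and Simon \cite{MS1,MS2}. The last step in the proof of Theorem \ref{thm.3}(b) subtracts leading terms, as in \cite{FG}.

If $\mu$ is not chain recurrent, no multicurve runs close to all of $\mu$. We therefore allow the strands of $[a]$ to end on the bottom of the thickened surface.

\subsection{Organization of the paper}
Section \ref{sec.lam} recalls facts about laminations. Section \ref{sec.tangles} contains the estimates for the tangles $[a]$. Theorems \ref{thm.1}, \ref{thm.2} and \ref{thm.3} are proved in Sections \ref{sec.trace}, \ref{sec.classical} and \ref{sec.teich}.

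\section{Laminations and degrees}\label{sec.lam}

In $\cS$ a crossing equals $q$ times one smoothing plus $q^{-1}$ times the other, and a trivial loop equals $-q^2-q^{-2}$. In a product the first factor is on top. The multicurves, including the empty one, form a basis. Over a field, $\cS$ is a Noetherian domain \cite{PS}, so it has a skew field.

\subsection{Train track neighborhoods}
The complement of $\mu$ consists of ideal triangles. A measured foliation $F$ is \emph{adapted} to $\mu$ if it is transverse to $\mu$ and has the following form in each triangle. There is one singular point, whose three prongs end on the three sides and cut the triangle into three \emph{spikes}. Every other leaf crosses a spike from side to side. Its \emph{depth} is the transverse measure between it and the singular point.

Cut off each spike along a leaf, shrink the resulting hexagons slightly away from $\mu$, and let $U$ be the complement of their interiors. The cuts are the \emph{cusps} of $U$. We call $U$ \emph{small} if all cusps have large depth. Then the leaves of $F$ in $U$ are short arcs, the \emph{ties}, and $U$ is a train track neighborhood of $\mu$; see \cite{PH,Th}. We choose the depths so that no tie contains two cusps. A tie containing a cusp is a \emph{switch}. The switches cut $U$ into rectangles, the \emph{branches}. Let $|e|>0$ be the transverse measure of the branch $e$.

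At a switch $v$, one large branch meets two small branches $v',v''$. The lattice $\La$ consists of the integer weights on branches satisfying the \emph{switch conditions}: the large weight is the sum of the two small ones. Put
\begin{equation}\label{eq.omega}
\ell_F(h)=|h|=\sum_eh(e)|e|,\qquad \omega(h,k)=\frac12\sum_v\big(h(v')k(v'')-h(v'')k(v')\big).
\end{equation}
For two multicurves transverse to the ties, $\omega$ counts their crossings with signs. We name the left and right small branches $v',v''$ in the order for which, with the first multicurve on top, a crossing has sign $\pm1$ when its smoothing transverse to the ties has coefficient $q^{\pm1}$.

\subsection{Shear coordinates}
Let $\cF(\mu)$ be the open set of $\la\in\MF$ having positive intersection number with every nonzero measured lamination supported in $\mu$. We collapse the unfoliated centers of the triangles, so that horocyclic foliations are adapted to $\mu$.

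\begin{theorem}[Thurston {\cite[\S\S4, 9]{Th}}, Bonahon \cite{Bo,Bo2}]\label{r.shear}
(a) The lattice $\La$, the form $\omega$ and the functional $\ell_F$ do not depend on $U$, and $\La,\omega$ do not depend on $F$. The lattice has rank $6g-6$, and $\omega$ is integral and nondegenerate.

(b) The map $X\mapsto F_\mu(X)$ is a homeomorphism from the Teichm\"uller space onto $\cF(\mu)$. Every adapted foliation is some $F_\mu(X)$, up to isotopy preserving $\mu$.

(c) The functional $\ell_X:=\ell_{F_\mu(X)}$ equals $\omega(\cdot,\sigma_X)$ up to a fixed sign, where $\sigma_X\in\La\otimes\BR$ is the shear cocycle. The map $X\mapsto\ell_X$ is a homeomorphism onto an open convex cone $C_\mu$.
\end{theorem}

\begin{lemma}\label{r.finite}
Let $E$ be a subset of a lattice in $\La\otimes\BR$ on which every $\ell\in C_\mu$ is bounded above. Then $\{h\in E\mid\ell(h)>-N\}$ is finite for all $\ell\in C_\mu$ and all $N$.
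\end{lemma}
\begin{proof}
Write $\ell$ as the barycenter of a full-dimensional simplex in $C_\mu$. Each vertex is bounded above on the set in question, and therefore also below.
\end{proof}

For $0\ne f\in\hY(\mu)$, the degree $\deg_\la f$ is a finite convex function of $\ell_\la\in C_\mu$. In particular it is continuous in $\la$.

\subsection{Generic foliations}\label{sec.generic}
Let $\Gamma_\la\subset\BR$ be the group generated by the numbers $i(\la,\beta)$, where $\beta$ is a multicurve. Call $\la$ \emph{generic} if its geodesic lamination is maximal and uniquely ergodic, distinct multicurves have distinct intersection numbers with $\la$, and $\Gamma_\la$ has rank $6g-6$. Almost every $\la$ is generic \cite{Ma,MS1,MS2}.

If $\la$ is generic, then $i(\la,\la')=0$ only when $\la'$ is proportional to $\la$. Thus $\la\in\cF(\mu)$ unless $\mu$ is the support of $\la$. A foliation $F$ representing $\la$ has only $3$-pronged singularities and no saddle connections. On the connected double cover $\hat\Sigma$ branched at the singularities, $F$ is given by a closed $1$-form all of whose leaves are dense.

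The \emph{measure} of a tangle is the $F$-measure of its projection. A link is \emph{transverse} if it has a blackboard framed diagram transverse to $F$.

\begin{lemma}\label{r.lead}
Suppose $F$ represents a generic $\la$.

(a) A transverse link of measure $m$ equals $q^k\beta$ plus terms of lower degree, where $\beta$ is a multicurve of degree $m$.

(b) Every multicurve is isotopic to a transverse link.

(c) If $F$ is adapted to $\mu$, then $\Gamma_\la\subset\ell_F(\La)$ and $\ell_F$ is injective on $\La$.
\end{lemma}
\begin{proof}
By \cite[Expos\'e 5]{FLP}, a closed curve transverse to $F$ is essential and minimizes measure in its homotopy class, and every essential simple closed curve is isotopic to a transverse one. Stacking components gives (b).

At each crossing of a transverse link, one smoothing is transverse to $F$ and the other can be strictly shortened. This gives (a).

The measure of a closed transverse curve is a period of the $1$-form. Every cycle in $\hat\Sigma$ is homologous to a cycle lying over $U$. Counting its passages through the branches with signs gives $h\in\La$ such that $|h|$ is its period. So $\Gamma_\la\subset\ell_F(\La)$, and injectivity follows by comparing ranks.
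\end{proof}

\section{Tangles carried by a lamination}\label{sec.tangles}

Fix $\mu$ and an adapted foliation $F$. Only Lemma \ref{r.close} requires $F$ to be generic.

\subsection{Stops and extended weights}
Leaves of $\mu$ spiral onto each closed leaf from both sides. Call the closed leaf \emph{absorbing} if they approach it in the same direction on the two sides.

A \emph{stop} is a point of a leaf together with a direction along the leaf. Put one stop on each absorbing leaf, in the direction of the spiralling. Put two stops, directed towards each other, on each leaf which is a side of a triangle; such a leaf is never closed. The resulting finite set $P$ is unique up to isotopy preserving $\mu$.

We take $U$ so that the stops lie on distinct ties which are not switches, and we subdivide the branches along these ties. A stop $p$ has an incoming branch $e_p^-$ and an outgoing branch $e_p^+$. An \emph{extended weight} $a$ consists of integers $a(e)$ satisfying the switch conditions, with no condition at the stops, and of two integers $l_p(a),r_p(a)$ for each stop. These will count the strands passing to the left and to the right of $p$. Put
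$$s_p(a)=a(e_p^-)-l_p(a)-r_p(a),\qquad n_p(a)=a(e_p^+)-l_p(a)-r_p(a),\qquad |a|=\sum_ea(e)|e|.$$
We call $a$ \emph{nonnegative} on $U$ if all $a(e),l_p,r_p,s_p,n_p$ are nonnegative.

When a cusp is moved deeper, additivity determines the new weights from the old ones, and conversely. So the lattice of extended weights does not depend on $U$. Intrinsically, it consists of the additive, homotopy invariant integer functions on arcs transverse to $\mu$ whose interiors avoid $P$ and whose ends lie in $(\Sigma\setminus\mu)\cup P$. Define sublattices
$$\La^+=\{a\mid n_p(a)=0\ \forall p\},\qquad \La^0=\{a\in\La^+\mid s_p(a)=0\ \forall p\}.$$
Forgetting $l_p,r_p$ gives a surjection $\pi:\La^0\to\La$. Its kernel is generated by the elements $\xi_p$ whose only nonzero entries are $l_p=-1$ and $r_p=1$.

A statement holds \emph{for large $a$} if there are $U$ and $M$ such that it holds for all $a\in\La^+$ with $a(e),l_p,r_p,s_p\ge M$ on $U$. Shrinking $U$ strengthens this condition. Any $U$ carries all small enough neighborhoods built from another adapted foliation, so the notion does not depend on $F$. It is also invariant under translation by a fixed element of $\La^+$.

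\begin{lemma}\label{r.large}
Large weights exist.
\end{lemma}
\begin{proof}
We show that every oriented branch of a small $U$ starts a path transverse to the ties which arrives at a stop in the direction of that stop. Follow a leaf of $\mu$. It accumulates on a minimal sublamination $\nu$.

If $\nu$ is not a closed leaf, it contains a side of a triangle. Our leaf then runs along the segment between the two stops on this side, and one of them has the required direction. If $\nu$ is a closed leaf, continue along it. Either it is absorbing in our direction and we reach its stop, or a side of a triangle spirals away from it in our direction. In the second case follow that side to its stops.

Thus every branch lies on a path joining two stops, and every stop is an end of such a path. Take a large multiple of the sum of finitely many such paths, and split each $a(e_p^+)$ into two large numbers $l_p,r_p$.
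\end{proof}

\subsection{Skein modules}
For a vector $s=(s_p)$ of nonnegative integers, mark a \emph{row} of $s_p$ points on a very short segment of the tie through each $p$. Let $\cM_s$ be the Kauffman bracket skein module of framed tangles in $\Sigma\times[0,1]$ ending at these points of $\Sigma\times\{0\}$. Stacking on top makes it a left $\cS$-module. Define $\deg m$ as the infimum of the numbers $d$ such that $m$ is a linear combination of tangles of measure at most $d$. On $\cM_0=\cS$ this is $\deg_F$, and $\deg(xm)\le\deg x+\deg m$.

Suppose $a\in\La^+$ is nonnegative on $U$. Draw $a(e)$ disjoint strands in each branch, transverse to the ties. At a stop $p$ let $l_p$ strands pass on the left and $r_p$ on the right, and let the middle $s_p$ strands descend to the row. With blackboard framing this defines
$$[a]\in\cM_{s(a)},\qquad \deg[a]\le|a|.$$
More generally, let $b$ be any nonnegative extended weight. In a small box just before each stop, put a crossingless matching of the $s_p(b)$ middle incoming strands, the $n_p(b)$ middle outgoing strands, and the points of a row. Denote the result by $[b;T]$, where $T$ stands for the matchings. Its degree is at most $|b|$. These tangles do not change if $U$ is replaced by a neighborhood carried by $U$ on which the weight is still nonnegative. In particular, for large $a$ the tangle $[a]$ does not depend on $U$ or $F$.

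For $m\in\cM_s$ and nonnegative $b\in\La^+$, define $m[b]\in\cM_{s+s(b)}$ by placing $[b]$ below $m$ and prolonging the ends of $m$ vertically. At each stop the row of $[b]$ is put immediately to the right of the row of $m$, and the passing strands of $[b]$ go around both rows. The map $m\mapsto m[b]$ is left $\cS$-linear and raises degree by at most $|b|$.

Draw $[a][b]$ transverse to the ties, and let $\omega(a,b)$ be its signed number of crossings. This does not depend on the drawing. It is given by \eqref{eq.omega} plus a term $\pm\frac12(ls'-rs'+sr'-sl'+ss')$ for each stop, where primes refer to $b$. Hence $\omega$ extends to an integral bilinear form on $\La^+$. On $\La^0$ it is the pull-back of Thurston's form.

\begin{lemma}\label{r.close}
Suppose $F$ is generic and $\sum s_p$ is even. There are a left $\cS$-linear map $J:\cM_s\to\cS$ and a number $|J|$ such that $\deg J(m)\le\deg m+|J|$, and such that $J[b]$ is a transverse link of measure $|b|+|J|$ whenever $s(b)=s$. Consequently $\Gamma_F=\ell_F(\La)$.
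\end{lemma}
\begin{proof}
In $\hat\Sigma$, the set of points reachable from a regular point by positively transverse paths is nonempty, open, and a union of leaves. So it contains all regular points. We can therefore join the points of the rows in pairs by paths transverse to $F$ which leave each endpoint in the direction of its stop. Let $J$ attach these paths below the tangle, and let $|J|$ be their total measure. For the last claim, apply Lemma \ref{r.lead} to $J[a]$ and $J[a+h]$ with $h\in\La^0$ and $a$ large.
\end{proof}

\subsection{Straightening}
Choose a \emph{middle tie} in the interior of each branch. The middle ties cut $U$ into disks, called \emph{pieces}, each containing one switch or one stop. A \emph{tangle in $U$} is a tangle whose projection lies in $U$ and is transverse to the middle ties. Its \emph{weight} $w$ counts the intersections with them; it need not satisfy the switch conditions. Squeezing each piece towards its central tie shows that the degree is at most $|w|=\sum w(e)|e|$.

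A tangle in $U$ is \emph{reduced} if
\begin{itemize}
\item in each switch piece it consists of disjoint arcs joining different middle ties;
\item in each stop piece it consists of parallel strands passing to the left and right of a box as above, and every arc in the box has an end on the row.
\end{itemize}
An arc joining the two small branches at a switch is an \emph{illegal turn}. The other two kinds of arcs are \emph{legal}. A reduced tangle without illegal turns has the form $[b;T]$. If a reduced tangle in $\cM_s$ has $n$ strands going out of the box at $p$, then
\begin{equation}\label{eq.flux}
w(e_p^-)-w(e_p^+)\le s_p-2n.
\end{equation}
If it has no illegal turn and $w(e_p^-)-w(e_p^+)=s_p$ for all $p$, then it is $[b]$ for some $b\in\La^+$.

\begin{lemma}\label{r.straight}
(a) Fix integers $l_p\ge0$. Every tangle in $U$ of weight $w$ is a linear combination of reduced tangles of weight at most $w$. We can require that, in each of them, exactly $l_p$ strands pass to the left of $p$ whenever at least $l_p$ strands pass $p$.

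(b) Suppose a reduced tangle of weight $w$ has both kinds of legal arcs at every switch and passes every stop on both sides. If it has an illegal turn at a cusp of depth $d$, then it is isotopic to a tangle in $U$ of weight $w'\le w+2$ with $|w'|=|w|-2d$.
\end{lemma}
\begin{proof}
(a) We use induction on $\sum w(e)$. The part of $\Sigma\times[0,1]$ over a piece is a ball. In a stop piece, isotope the outgoing strands to the left of the row, and view the tangle as going from the incoming points to the outgoing points followed by the row. Now expand the tangle in every piece in crossingless matchings. An innermost arc returning to a middle tie can be pushed through that tie, which lowers the weight. The remaining terms are reduced, with all passing strands on the left.

To move a passing strand to the right, isotope it over the box and resolve the new crossings. The state transverse to the ties is the desired tangle, and its coefficient is a power of $q$. Any other state meets some tie of $e_p^-$ or $e_p^+$ in fewer points, so the induction applies to it.

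(b) By the hypotheses, the innermost illegal turn continues in both directions along $\partial U$, following the two long sides of the hexagon adjacent to the cusp. Push this arc across the hexagon onto the third long side. If the cusps of the hexagon have depths $d,d',d''$, we replace sides of measures $d+d'$ and $d+d''$ by one of measure $d'+d''$. A side runs through each branch at most twice.
\end{proof}

The hypotheses of (b) are easy to meet near a large weight. Suppose $a\in\La^+$, and a reduced tangle in $\cM_{s(a)}$ satisfies $|w(e)-a(e)|\le K$ for all $e$. At a switch with large branch $e_0$ and small branches $e_1,e_2$, the number of arcs from $e_0$ to $e_1$ is $\frac12(w(e_0)+w(e_1)-w(e_2))$. By \eqref{eq.flux}, at most $K$ strands go out of each box. Hence
\begin{equation}\label{eq.many}
\#\{\text{arcs from $e_0$ to $e_1$}\}\ge a(e_1)-2K,\qquad \#\{\text{strands passing $p$}\}\ge a(e_p^+)-2K.
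\end{equation}

\subsection{Tangles of low degree}

\begin{lemma}\label{r.small}
Given $N>0$, every small enough $U$ has the following properties.
\begin{itemize}
\item[(U1)] Every cusp has depth at least $N$.
\item[(U2)] Let $u\ge0$ be integer branch weights satisfying the switch conditions, with $u(e_p^-)\ge u(e_p^+)$ for all $p$. If $|u|<N$, then $u$ is a sum of weights of closed leaves.
\item[(U3)] The closed leaves run through disjoint embedded cycles of branches, called \emph{circles}. The only stops on circles are those of the absorbing leaves. The other branches attached to the circle of an absorbing leaf all enter it in the direction of the stop. For any other circle, they enter on one side and leave on the other.
\end{itemize}
\end{lemma}
\begin{proof}
Property (U1) is clear. Property (U3) holds because the ties are short and all leaves near a closed leaf spiral onto it.

For (U2), fix $U_0$. If $u\ge0$ on $U\subset U_0$, then $u\ge0$ on $U_0$. So there are only finitely many candidates with $|u|<N$, and it is enough to treat one which is nonnegative on every $U$. On each tie such a $u$ is a nonnegative integer valued measure, hence a finite sum of atoms on leaves. The mass is constant along a leaf away from the stops. Since it is finite on each tie, it vanishes on every infinite half-leaf without stops. On a side of a triangle the two incoming half-leaves thus have mass $0$, and $u(e_p^-)\ge u(e_p^+)$ forces mass $0$ between the stops. Only closed leaves remain.
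\end{proof}

Around each closed leaf $c$ fix a thin annulus $A\cong S^1\times[-1,1]$, with $c=S^1\times\{0\}$ and with vertical ties. Along the circle of $c$ we draw diagrams inside $A$, the strands of the attached branches crossing $\partial A$ at the switches.

Given $N$ and $U$ as in Lemma \ref{r.small}, put $K=N/\min_e|e|$. Let $V(U,N)$ be the set of nonnegative $a\in\La^+$ with $a(e)\ge2K+3$ for all $e$.

\begin{lemma}\label{r.low}
Let $w\in V(U,N)$, and let $D\in\cM_{s(w)}$ be a crossingless tangle in $U$ of weight at most $w$. Then $\deg D\le|w|-N$ in each of the following cases.
\begin{itemize}
\item[(i)] The weight of $D$ is less than $w(e)$ on some branch $e$ outside the circles.
\item[(ii)] $D$ contains a small arc joining two adjacent points of a row.
\item[(iii)] For one of the annuli $A$, an arc of $D\cap A$ cuts off a disk containing no stop.
\end{itemize}
\end{lemma}
\begin{proof}
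Apply Lemma \ref{r.straight}(a) with all $l_p=1$, and consider a resulting reduced tangle of weight $w'\le w$. We may assume $|w'|>|w|-N$. Then $w-w'\le K$, so \eqref{eq.many} applies. If there is an illegal turn, Lemma \ref{r.straight}(b) and (U1) give the bound. Otherwise $u=w-w'$ satisfies the hypotheses of (U2), by \eqref{eq.flux}. Then $w'=w$ outside the circles, and $w'(e_p^-)-w'(e_p^+)=s_p(w)$ at every stop.

This last possibility is excluded in case (i). In case (ii), keep the small arc fixed during the straightening. Then $w'(e_p^-)-w'(e_p^+)\le s_p(w)-2$, so it is excluded again.

In case (iii), take an innermost such disk and delete the trivial loops in it. Its arc joins consecutive points of $D\cap\partial A$. Isotope the arc close to the segment of $\partial A$ between them; no weight increases. If this segment lies between adjacent strands of one attached branch, push the arc through the middle tie of that branch and use (i). Otherwise the arc follows $\partial U$ from one attached branch to the next, and makes an illegal turn at the cusp between them. Straighten $D$ keeping this arc fixed. It can be disturbed only by a push through the middle tie of an attached branch, after which the argument for (i) applies. In all other terms the illegal turn survives.
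\end{proof}

\subsection{Products}

\begin{proposition}\label{r.product}
If $a,b\in V(U,N)$, then
$$\deg\big([a][b]-q^{\omega(a,b)}[a+b]\big)\le|a+b|-N.$$
\end{proposition}
\begin{proof}
We first choose a drawing near each closed leaf $c$. If $c$ is not absorbing, every component of $[a]$ in $A$ is an arc from one boundary circle to the other. If $c$ is absorbing, let $m_L,m_R>0$ be the numbers of strands entering from the two sides. Then $s_p=m_L+m_R$. The $l_p$ strands passing on the left, together with those entering from the left, return as the leftmost $l_p+m_L$ strands, and likewise on the right. So every component in $A$ can be drawn as an arc from $\partial A$ to the stop, staying on one side of $c$.

In both cases draw these arcs, for $[a]$ and for $[b]$, as straight segments in the coordinates of $A$. They are transverse to the ties and to the horizontal circles. In a very small disk at the stop, braid the ends to their positions in the row. Elsewhere use any drawing transverse to the ties, with crossings in the interiors of the branches.

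Resolve all crossings. The state transverse to the ties contributes $q^{\omega(a,b)}[a+b]$. Let $D$ be another state, and consider a crossing where it has the other smoothing.

If this crossing lies outside the circles, take the middle tie through it; then Lemma \ref{r.low}(i) applies. If it lies in the small disk at an absorbing stop, the matching in that disk has fewer through strands than the braid, and Lemma \ref{r.low}(ii) applies. Otherwise it lies on a horizontal circle of some $A$. Together with a component of $\partial A$, this circle bounds an annulus containing no stop. The diagram $D$ meets the circle in fewer points than it meets that component of $\partial A$. So some arc returns to $\partial A$, and Lemma \ref{r.low}(iii) applies.
\end{proof}

\subsection{Moving strands across a stop}
Let $\bT$ be the quantum torus of $(\La^0,\omega)$, and let $\pi:\bT\to\cY(\mu)$ be the induced homomorphism. For $t=\sum c_hy^h\in\bT$ and large $a$, put
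$$t*a=\sum_hc_hq^{\omega(h,a)}[a+h]\in\cM_{s(a)}.$$
Bilinearity of $\omega$ gives
\begin{equation}\label{eq.star}
(ty^h)*a=q^{\omega(h,a)}\,t*(a+h).
\end{equation}
For expressions depending on $a$, we write $f(a)\equiv_Ng(a)$ if $\deg(f(a)-g(a))\le|a|-N$ for large $a$.

\begin{lemma}\label{r.slide}
If $\pi(t)=0$, then $t*a\equiv_N0$ for every $N$.
\end{lemma}
\begin{proof}
By \eqref{eq.star}, the elements satisfying the conclusion form a right ideal $I$. The kernel of $\pi$ is generated by the central elements $y^{\xi_p}-1$, so it suffices to show that these lie in $I$.

Suppose $p$ lies on a side of a triangle. In $[a]$, isotope the nearest strand on the left over the row to its right side, and resolve its crossings with the ends. The state transverse to the ties is $q^{\omega(\xi_p,a)}[a+\xi_p]$. Lemma \ref{r.low}(i) applies to the other states. Hence $y^{\xi_p}-1\in I$.

Suppose $p$ lies on an absorbing leaf $c$. Let $c_L,c_R\in\La^0$ be the weights of $c$ passing to the left and to the right of $p$, so that $\xi_p=c_R-c_L$. Compute $c\,[a]$ by drawing $c$ as a horizontal circle in the left half of $A$, with $[a]$ drawn as in Proposition \ref{r.product}. The two constant states give $(y^{c_L}+y^{-c_L})*a$. Lemma \ref{r.low}(iii) applies to every other state. We may equally draw $c$ in the right half. Therefore $I$ contains
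$$y^{c_L}+y^{-c_L}-y^{c_R}-y^{-c_R}=(y^{c_L}-y^{c_R})(1-y^{-c_L-c_R}).$$
It then contains $(y^{c_L}-y^{c_R})(1-y^{-k(c_L+c_R)})$ for all $k\ge1$. Since $|c_L+c_R|>0$, letting $k\to\infty$ shows $y^{c_L}-y^{c_R}\in I$.
\end{proof}

\subsection{Action of a skein on a large tangle}

\begin{proposition}\label{r.span}
For $x\in\cS$ and $N>0$ there are a finite set $H\subset\La^0$ and coefficients $c_h(a)\in\cR$ such that
$$x[a]\equiv_N\sum_{h\in H}c_h(a)[a+h].$$
\end{proposition}
\begin{proof}
Straightening produces unwanted terms $[b;T]$. To control them we move the stops backwards, straighten there, and then move them forwards again.

Fix a neighborhood $U_1$. Since its complement consists of disks, we can write $x$ as a combination of links in $U_1$ whose weights satisfy $|w|\le C$. Move each stop $p$ backwards along its leaf through a measure $L_p\ge C+N$. Choose the $L_p$ so that the new stops $P'$ lie on distinct ties of $U_1$ which are not switches.

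\emph{Step 1.} Let $a'$ be a large weight for $P'$, and put $s=s(a')$. Apply parts (a) and (b) of Lemma \ref{r.straight} alternately to $x[a']$ in $U_1$, with $l_p=l_p(a')$. Set a term aside as soon as its weight satisfies $|w|\le|a'|-N$.

Each use of (b) lowers $|w|$ by at least twice the least depth of a cusp of $U_1$. So the number of uses leading to any one term is bounded independently of $a'$. Hence $w-a'$ is bounded above. For terms not set aside it is also bounded below. By \eqref{eq.many}, the hypotheses of (b) hold throughout when $a'$ is large.

Thus, up to terms of degree at most $|a'|-N$, the element $x[a']$ is a combination of reduced tangles $[b;T]$ with $|b|\le|a'|+C$. Here $l_p(b)=l_p(a')$, and $n_p(b)$ is bounded by \eqref{eq.flux}. So $b-a'$ lies in a finite set independent of $a'$.

\emph{Step 2.} Let $\varphi$ be the end of an isotopy of $\Sigma$ which preserves each leaf of $\mu$ and slides $P'$ forwards to $P$. It induces a left $\cS$-linear map of skein modules. This map attaches below each tangle the paths traced by its endpoints, so it raises degrees by at most $\sum s_pL_p$. The weight $a=\varphi a'$ is large exactly when $a'$ is. For the weights $b$ of Step 1 and large $a'$, we have
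$$\varphi[b;T]=[\varphi b;T],\qquad |\varphi b|=|b|+\sum_p\big(b(e_p^-)-b(e_p^+)\big)L_p.$$
The second identity holds because a transverse arc gains the weight $b(e_p^-)-b(e_p^+)$ each time the stop $p$ crosses it. In particular $|a|=|a'|+\sum s_pL_p$.

The terms set aside now have degree at most $|a|-N$. If $b(e_p^-)-b(e_p^+)<s_p$ for some $p$, then \eqref{eq.flux} gives
$$\deg\varphi[b;T]\le|a|+C-L_p\le|a|-N.$$
Every remaining term is $[\varphi b]$ with $\varphi b-a$ in a fixed finite subset of $\La^0$.
\end{proof}

\section{The quantum trace map}\label{sec.trace}

\subsection{Stabilization}

\begin{proposition}\label{r.stable}
For $x\in\cS$ and $N>0$ there is $t\in\bT$ such that $x[a]\equiv_Nt*a$.
\end{proposition}
\begin{proof}
Take $H$ from Proposition \ref{r.span}, and choose $d\ge0$ bounding $\deg x$ and all $|h|$ with $h\in H$. Let $V=V(U,N+d)$ for a small enough $U$. Choose one weight $a_0$ so large that $a_0\in V$, $a_0+H\subset V$, and the estimate of Proposition \ref{r.span} holds for $a_0$. Then for some $t=\sum_{h\in H}c_hy^h$,
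\begin{equation}\label{eq.one}
\deg(x[a_0]-t*a_0)\le|a_0|-N.
\end{equation}
Multiply on the right by $[b]$, where $b\in V$, and use Proposition \ref{r.product}. Up to terms of degree at most $|a_0+b|-N$, we get
$$q^{\omega(a_0,b)}x[a_0+b]=\sum_hc_hq^{\omega(h,a_0)+\omega(a_0+h,b)}[a_0+b+h]=q^{\omega(a_0,b)}\,t*(a_0+b).$$
Every large $a$ has the form $a_0+b$ with $b\in V$.
\end{proof}

\begin{lemma}\label{r.unique}
Suppose $F$ is generic. If $t*a\equiv_N0$, then $\deg_F\pi(t)\le-N$.
\end{lemma}
\begin{proof}
By Lemma \ref{r.slide} we may assume that $\pi$ is injective on the support of $t$. The numbers $|h|$ on this support are then distinct, by Lemma \ref{r.lead}(c). Fix a large $a$. Lemmas \ref{r.close} and \ref{r.lead}(a) show that $J(t*a)$ has degree exactly $\deg_F\pi(t)+|a|+|J|$. By hypothesis its degree is at most $|a|-N+|J|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.1}}
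\emph{Step 1. Definition.} Suppose $F$ is generic. Choose $t_N$ as in Proposition \ref{r.stable}. By Lemma \ref{r.unique}, the part of $\pi(t_N)$ of degree greater than $-N$ is determined by $x$. So we may define
$$\tr_\mu(x)=\lim_{N\to\infty}\pi(t_N)=\sum_hc_h(x)y^h\in\hY_F(\mu).$$
By Lemma \ref{r.slide}, this series is characterized as follows: for every $N$ and any lifts $\tilde h\in\La^0$,
\begin{equation}\label{eq.def}
x[a]\equiv_N\sum_{|h|>-N}c_h(x)\,q^{\omega(\tilde h,a)}[a+\tilde h].
\end{equation}
Thus $\tr_\mu$ is $\cR$-linear, sends $1$ to $1$, and commutes with change of the ground ring.

\emph{Step 2. Leading terms.} Take $x$ to be a multicurve $\beta$, and apply $J$ to \eqref{eq.def}. The link $\beta J[a]$ can be drawn as a transverse link of measure $i(F,\beta)+|a|+|J|$. Comparing leading terms by Lemma \ref{r.lead}, we find
\begin{equation}\label{eq.top}
\tr_\mu(\beta)=q^ky^{h_\beta}+\text{terms of lower degree},\qquad |h_\beta|=i(F,\beta).
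\end{equation}
Distinct multicurves have distinct degrees. So $\tr_\mu$ preserves $\deg_F$, and in particular it is injective.

\emph{Step 3. Products.} Let $x,x'$ have degree at most $d\ge0$. Let $t,t'\in\bT$ be the lifted truncations of their series used in \eqref{eq.def}. By \eqref{eq.def} and \eqref{eq.star},
$$xx'[a]\equiv_{N-d}x\,(t'*a)\equiv_{N-d}(tt')*a.$$
Letting $N\to\infty$ gives $\tr_\mu(xx')=\tr_\mu(x)\tr_\mu(x')$.

\emph{Step 4. Independence of choices.} Up to isotopy preserving $\mu$, the pairs $(F,P)$ form a connected family, parametrized by $\ell_F\in C_\mu$ and the positions of the stops on their leaves. The generic pairs are dense. Fix $x$, $h\in\La$, and a pair which need not be generic. It is enough to show that $c_h(x)$ is constant on the generic pairs near it.

Choose $N>2$ with $|h|>3-N$, and take $U,d,a_0,t$ as in the proof of Proposition \ref{r.stable}. By Theorem \ref{r.shear}, all nearby pairs are obtained by keeping $U$, its ties and its stops, changing the numbers $|e|$ slightly, and refoliating the hexagons accordingly. After a small enough change, Lemma \ref{r.small} still holds for $U$ with $N+d-1$ in place of $N+d$, and the new set $V(U,N+d-1)$ contains $V$. The error in \eqref{eq.one} is a fixed finite combination of tangles of measure less than $|a_0|-N+1$, and these measures vary continuously.

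The proof of Proposition \ref{r.stable} therefore gives $x[a]\equiv_{N-2}t*a$ for all nearby pairs, with the same $t$. For the generic ones, $c_h(x)$ is the coefficient of $y^h$ in $\pi(t)$. So $\tr_\mu$ depends only on $\mu$. Equivariance follows by transport of structure.

\emph{Step 5. The completion.} If $c_h(x)\ne0$, then $\ell_\la(h)\le\deg_\la x$ for generic $\la\in\cF(\mu)$, and hence for all $\la\in\cF(\mu)$. Lemma \ref{r.finite} gives $\tr_\mu(x)\in\hY(\mu)$. The identity $\deg_\la\tr_\mu(x)=\deg_\la x$ extends to all $\la\in\cF(\mu)$ by continuity. \qed

\begin{remark}
Suppose $\mu$ is chain recurrent, so that every $U$ carries multicurves with positive weights. Step 1 of Proposition \ref{r.span} applies to weights with all $s_p=0$, and we may take $[a_0]$ in \eqref{eq.one} to be a multicurve. This gives a formula without stops. If $a\in\La$ has large enough weights on a small enough $U$, then
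$$c_h(x)=q^{-\omega(h,a)}\cdot\big(\text{coefficient of the multicurve $[a+h]$ in $x[a]$}\big).$$
For a triangulated marked surface, with $[a]$ a normalized monomial in the edges, the same recipe gives Muller's embedding. By \cite[Theorem 1]{Le}, that embedding is the Bonahon--Wong quantum trace up to a monomial change of variables.
\end{remark}

\section{The classical limit}\label{sec.classical}

In this section $q=1$ and we prove Theorem \ref{thm.2}. A metric $X$ defines a ring homomorphism $\ev_X:\cS\to\BR$; see \cite{BW,DT}. Up to sign, it sends a link to the product of the traces of the holonomies of its components. It sends an essential simple closed curve $\gamma$ to $2\cosh(L_X(\gamma)/2)$.

\subsection{A convergent expansion}
By \cite[Theorem D]{Bo}, for every $X$ and $\theta\in\La\otimes\BR$ there is a pleated surface with pleating locus $\mu$, intrinsic metric $X$, and bending cocycle $\theta$ modulo $2\pi\La$. Its holonomy in $PSL_2(\mathbb C)$ depends holomorphically on $\sigma_X+i\theta$. So $\ev_X(\gamma)$ extends to a holomorphic function $f$ on the simply connected domain $C_\mu+i\Hom(\La,\BR)$, equal up to sign to the trace of $\gamma$. It is invariant when $\theta$ changes by an element of $4\pi\La$. Hence, for some integer $n$, it has a Laurent expansion
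\begin{equation}\label{eq.laurent}
f(\ell)=\sum_{h\in\frac1n\La}c'_he^{\ell(h)/2}
\end{equation}
which converges absolutely and locally uniformly on this domain.

Bending does not increase translation lengths. Cauchy's estimate thus gives
$$|c'_h|\,e^{\ell_X(h)/2}\le2e^{L_X(\gamma)/2}.$$
For $t\ge1$ let $X_t$ be the metric with $\ell_{X_t}=t\ell_X$. Thurston's stretch map $X\to X_t$ is $t$-Lipschitz \cite{Th}. Letting $t\to\infty$, we see that $c'_h\ne0$ implies $\ell_X(h)\le L_X(\gamma)$. By Lemma \ref{r.finite}, only finitely many exponents in \eqref{eq.laurent} exceed any given bound. It remains to prove $c'_h=c_h$.

\subsection{Asymptotics along a stretch ray}
Fix $X$ such that $F=F_\mu(X)$ is generic, and write $\ev_t=\ev_{X_t}$. All estimates below are for $t\to\infty$.

The stretch map preserves $\mu$ and the horocycles, and multiplies depths and lengths along $\mu$ by $t$. An arc of the horocyclic foliation which crosses spikes at depths $d_j$ has length $\sum e^{-td_j}$ in $X_t$. A transverse path of measure $m$ is homotopic to a finite concatenation of segments of $\mu$ and such arcs, with the same measure. So it has a representative of length at most $tm+O(1)$. A closed transverse curve has geodesic length at least $tm$. (Compare \cite{Pa}.) In particular
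\begin{equation}\label{eq.growth}
\ev_t(z)=O\big(e^{t\deg z/2}\big)\qquad\text{for }z\in\cS.
\end{equation}
By Lemma \ref{r.lead}(a), the value of $\ev_t$ on a transverse link of measure $m$ is positive for large $t$. It is then at least $e^{tm/2}$.

Fix $N$, a neighborhood $U$ as in Lemma \ref{r.small}, and $b\in V(U,N)$. No component of $[b]$ is a closed leaf, by the first paragraph of the proof of Proposition \ref{r.product}. So by (U2) each component $\alpha$ has measure $|\alpha|\ge N$. Represent $\alpha$ by segments of $\mu$ joined by arcs of ties. By (U1) these arcs have length $O(e^{-tN})$. In frames tangent to the leaves, a segment of measure $m$ has holonomy $\operatorname{diag}(e^{tm/2},e^{-tm/2})$, and each arc of a tie has holonomy $I+O(e^{-tN})$. Hence $\alpha$ has holonomy
$$\pm e^{t|\alpha|/2}\big(\operatorname{diag}(1,0)+O(e^{-tN})\big).$$

Let $G_j(t)$ be the holonomies of the paths attached by $J$, in the frames at the stops, and let $m_j$ be their measures. Then $\|G_j\|=O(e^{tm_j/2})$. Reversing a path and its frames transposes $G_j$, up to sign. Now compute the trace of each component of $J[b]$. The lower bound for its geodesic length shows that the relative error is $O(e^{-tN})$. So
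$$\ev_t(J[b])=e^{t|b|/2}\prod_j|G_j(t)_{11}|\cdot\big(1+O(e^{-tN})\big).$$
The product depends only on $J$. Therefore, for $h\in\La^0$ and large $a$,
\begin{equation}\label{eq.ratio}
\ev_t(J[a+h])\big/\ev_t(J[a])=e^{t|h|/2}\big(1+O(e^{-tN})\big).
\end{equation}

Take $N\ge\deg\gamma$. Apply $\ev_t\circ J$ to \eqref{eq.def}, with $x=\gamma$ and one large $a$, and divide by $\ev_t(J[a])$. By \eqref{eq.growth} and \eqref{eq.ratio},
$$\ev_t(\gamma)=\sum_{|h|>-N}c_he^{t|h|/2}+O(e^{-tN/2}).$$
The expansion \eqref{eq.laurent} gives the same formula with $c'_h$. Both sums are finite, and $h\mapsto|h|$ is injective. So the coefficients agree when $|h|>-N$. Since $N$ is arbitrary, Theorem \ref{thm.2} follows. \qed

\section{The quantum Teichm\"uller space}\label{sec.teich}

In this section $\cR$ is a field, and $\tilde\cS$ is the skew field of $\cS$.

\subsection{Change of coordinates and proof of Theorem \ref{thm.3}(a)}
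Let $\la\in\cF(\mu)$ be generic. Since $\ell_\la$ is injective, every nonzero element of $\hY_\la(\mu)$ has a single leading monomial. So $\hY_\la(\mu)$ is a complete skew field, and $\tr_\mu$ extends to a degree preserving embedding of the completion of $\tilde\cS$. We show that the image of $\tilde\cS$ is dense.

Let $h_1,\dots,h_{6g-6}$ be a basis of $\La$. Since $\Gamma_\la=\ell_\la(\La)$, there are $z_i\in\tilde\cS$ and $\delta>0$ such that
$$\tr_\mu(z_i)=y^{h_i}(1+\text{terms of degree}\le-\delta).$$
Scalar multiples of ordered Laurent monomials in the $z_i$ approximate every $y^h$ in the same sense, with the same $\delta$. A series $f$ has only finitely many terms of degree greater than $\deg f-\delta$. So subtracting an element of $\tr_\mu(\tilde\cS)$ lowers its degree by at least $\delta$. Iterating proves density. \qed

\subsection{Degrees of multicurves}
Suppose the components of a multicurve $\beta$ are leaves of a maximal lamination $\mu$. Counting intersections with $\beta$ defines a cocycle $b\in\La_\mu$, and
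\begin{equation}\label{eq.linear}
\ell_\nu(b)=i(\nu,\beta)\qquad\text{for all }\nu\in\cF(\mu).
\end{equation}
Such a $\mu$ exists for every $\beta$, and we may choose it with a closed leaf. Then $\cF(\mu)$ contains every generic foliation.

\begin{lemma}\label{r.values}
If $\la$ is generic, every nonnegative element of $\Gamma_\la$ equals $i(\la,\beta)$ for a multicurve $\beta$.
\end{lemma}
\begin{proof}
Choose $\mu$ with $\la\in\cF(\mu)$. The leading exponents $h_\beta$ of \eqref{eq.top} form a submonoid $E\subset\La_\mu$, by Lemma \ref{r.lead}. Suppose a linear functional $u$ is nonnegative on $E$. For small $\varepsilon>0$ we have $\ell_\la+\varepsilon u=\ell_\nu$ with $\nu\in\cF(\mu)$. For every multicurve $\beta$,
$$i(\nu,\beta)=\deg_\nu\tr_\mu(\beta)\ge\ell_\nu(h_\beta)\ge i(\la,\beta).$$
Weighted curves are dense in $\MF$, so $i(\la,\nu)\le i(\nu,\nu)=0$. Thus $\nu$ is proportional to $\la$, and $u$ is proportional to $\ell_\la$. It follows that the convex cone generated by $E$ contains the open half-space $\{\ell_\la>0\}$.

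Let $0<d\in\Gamma_\la=\ell_\la(\La_\mu)$. The corresponding lattice point is a nonnegative rational combination of points of $E$. So $nd=i(\la,\beta)$ for a positive integer $n$ and a multicurve $\beta$. Choose $\mu'$ and $b\in\La_{\mu'}$ for $\beta$ as in \eqref{eq.linear}, and write $d=\ell_\la(h)$ with $h\in\La_{\mu'}$. Injectivity of $\ell_\la$ gives $b=nh$. So all multiplicities in $\beta$ are divisible by $n$, and $d=i(\la,\beta/n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.3}(b)}
The map $x\mapsto(\tr_\mu(x))$ is an injective homomorphism into the algebra of regular families. Let $f=(f_\mu)$ be a nonzero regular family. Any two sets $\cF(\mu)$ share a generic point, so every $f_\mu$ is nonzero.

\emph{Step 1.} The continuous functions $\la\mapsto\deg_\la f_\mu$ agree at generic points, and hence on all overlaps. The sets $\cF(\mu)$ cover $\MF$: given $\la$, take for $\mu$ the support of a generic lamination not proportional to $\la$. We obtain a continuous homogeneous function $D_f:\MF\to\BR$. On each $\cF(\mu)$ it is a convex function of $\ell_\la$.

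\emph{Step 2.} We show that $D_f\ge0$. Let $c$ be an essential simple closed curve, let $\mu$ have $c$ as a leaf, and let $\la=F_\mu(X)$. The Dehn twist $T_c$ preserves $\mu$. Twisting along a closed leaf translates the shear cocycle by a multiple of the counting cocycle of that leaf, so $\sigma_{T_c^nX}=\sigma_X\pm nL_X(c)\,c$. Hence $\ell_{T_c^n\la}$ is affine in $n$, and
$$D_f(T_c^n\la)+D_f(T_c^{-n}\la)\ge2D_f(\la).$$
As $n\to\infty$, both $T_c^{n}\la/n$ and $T_c^{-n}\la/n$ converge to $i(\la,c)\,c$, and $i(\la,c)>0$. Dividing by $n$ gives $D_f(c)\ge0$. By density $D_f\ge0$ everywhere.

\emph{Step 3.} Fix a generic $\la$. By Step 2 and Lemma \ref{r.values}, $D_f(\la)=i(\la,\beta)$ for a multicurve $\beta$. Choose $\mu$ and $b$ as in \eqref{eq.linear}. Since $\ell_\la$ is injective, the leading exponent of $f_\mu$ at $\la$ is $b$. Therefore
$$D_f(\nu)\ge\ell_\nu(b)=i(\nu,\beta)$$
for $\nu\in\cF(\mu)$, and by density for all $\nu\in\MF$. By \eqref{eq.top}, we can subtract a scalar multiple of the family of $\beta$ to cancel this leading term. The resulting regular family $f'$ is either zero, or satisfies $D_{f'}\le D_f$ and $D_{f'}(\la)<D_f(\la)$.

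Repeat this with the same $\la$. The multicurves used are distinct, and all satisfy $i(\cdot,\beta)\le D_f$. Testing against a finite filling family of curves shows that there are only finitely many such multicurves. So the process reaches zero, and $f$ comes from $\cS$. \qed

\end{document}
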